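\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rela}{\mathbf{A}}
\newcommand{\relb}{\mathbf{B}}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\fH}{\mathcal{H}}
\newcommand{\HOM}[1]{\textsc{Hom}(#1)}
\newcommand{\HOMP}[1]{p\textsc{-Hom}(#1)}
\newcommand{\adw}{\mathsf{adw}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\old}{\mathsf{old}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{\bf Tractable Means Parallelizable:\\
Sweeps and the Complexity of Conjunctive Queries of Unbounded Arity}
\author{Claude}
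\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the evaluation of conjunctive queries whose hypergraphs come from a
fixed class, with no bound on the arity and with the query as part of the input.
Bounded submodular width marks the limit of fixed-parameter tractability for this
problem. We prove that on every class of bounded submodular width the problem is in
$\NC$: it has uniform circuits of polynomial size and depth $O(\log^5 N)$.
Hence, unless $\mathrm{FPT}=\mathrm{W}[1]$, a computably enumerable class of
hypergraphs is fixed-parameter tractable exactly when it is in $\NC$. The proof
rests on \emph{sweeps}, which are one-parameter families of separators. We compute
from the query alone, in parallel, a tree of sweeps of logarithmic depth. We then
show that every solution is captured by one of the decompositions that this tree
describes, and that the assignments to its bags can be listed in polylogarithmic
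depth. We also obtain the equivalence of fixed-parameter tractability and $\NC$ for
all computably enumerable classes of structures of bounded arity.
\end{abstract}

\section{Introduction}

To evaluate a Boolean conjunctive query on a database is to decide whether a
relational structure $\rela$, the query, has a homomorphism to a relational
structure $\relb$, the database. The problem is NP-complete, and a long line of work
asks which restrictions on $\rela$ make it easy. For a class $\fA$ of structures,
$\HOM{\fA}$ denotes the problem under the promise that $\rela\in\fA$. For a class
$\fH$ of hypergraphs, $\HOM{\fH}$ denotes the problem under the promise that the
hypergraph of $\rela$ is in $\fH$. A prefix $p$ indicates that $\rela$, respectively
its hypergraph, is taken as the parameter.

One wants to know two things about these problems: which of them are tractable, and
how easy the tractable ones are. This article addresses the second question when the
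arity is unbounded.

\subsubsection*{Known classifications.}
For bounded arity, Grohe~\cite{Grohe} showed that $\HOMP{\fA}$ is W[1]-hard unless
the cores of $\fA$ have bounded treewidth, in which case $\HOM{\fA}$ is in
polynomial time~\cite{DKV}. Chen and M\"uller~\cite{CMfine,CMhier} resolved the
tractable cases into a hierarchy governed by pathwidth, tree depth and stack depth.
They also determined, under a hypothesis from parameterized space complexity, when
the unparameterized problem is in logarithmic space. Their classification assumes
bounded arity.

Without that assumption, the guarantees weaken as the width measures become more
general. Bounded hypertree width places the problem in LOGCFL, and so in $\NC^2$
\cite{GLS}. Bounded fractional hypertree width gives polynomial time
\cite{GM,MarxApprox}. Bounded submodular width gives fixed-parameter tractability
\cite{Marx}; see \cite{PANDA,Guanaco} for faster algorithms. Marx~\cite{Marx} proved
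that this last condition is necessary under the Exponential Time Hypothesis. After
refutations of that hypothesis were announced, Lanzinger~\cite{Lanz} proved
necessity under $\mathrm{FPT}\neq\mathrm{W}[1]$. He also showed that the tractable
classes can be solved in quasipolynomial time $N^{(\log N)^{1+o(1)}}$, which is the
best published bound that we know for them. We know of no earlier parallel algorithm
even for bounded fractional hypertree width. The constant-time algorithms
of~\cite{KSS} treat the query as fixed.

\subsection{Contributions}

\subsubsection*{A parallel algorithm.}
Our main theorem shows that the parallelizability of acyclic queries extends all the
way to the frontier of tractability. We state it for adaptive width, which is at most
submodular width.

\begin{theorem}\label{thm:main}
For every integer $w\ge1$ there is an $\NC^5$ algorithm that, given similar
structures $\rela$ and $\relb$, does one of the following, always correctly:
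\begin{enumerate}\itemsep=0pt
\item[--] it outputs a homomorphism from $\rela$ to $\relb$;
\item[--] it reports that no such homomorphism exists;
\item[--] it reports that the hypergraph of $\rela$ has adaptive width greater
than $w$.
\end{enumerate}
\end{theorem}

The theorem is unconditional, and no decomposition is supplied with the input. The
degree of the polynomial bounding the circuit size depends on $w$; the exponent of the
logarithm in the depth does not.

\subsubsection*{A classification.}
Combining Theorem~\ref{thm:main} with the known hardness result, we find that
fixed-parameter tractability, polynomial time and $\NC$ single out the same classes
of hypergraphs (Corollary~\ref{cor:hyper}). So no tractable class is P-complete,
unless $\mathrm{P}=\NC$. Restrictions on the database behave differently, as Horn
satisfiability shows. A short separate argument gives the same equivalence for classes
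of structures of bounded arity (Corollary~\ref{cor:arity}).

\subsubsection*{Sweeps.}
The difficulty with submodular width is that the right decomposition depends on the
database, and even on the solution sought. The known algorithms find it by
repeatedly inspecting the database and splitting it. We instead prepare all the
decompositions in advance.

A sweep offers a separator for each threshold $\tau\in(0,1)$. For any fixed solution,
the values on the separator at a random threshold have a description of expected
length $O(\log N)$. We arrange sweeps in a binary tree of logarithmic depth, using
only the query. A choice of one threshold per node yields a decomposition.

Three obstacles then remain. First, the boundary of a node contains remnants of
logarithmically many earlier separators, and their description lengths must not add
up. We prevent this by looking a constant number of levels ahead. Second, the
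thresholds along a branch must be named with $O(\log N)$ bits in total, although each
ranges over polynomially many values. We draw them from one walk on an expander.
Third, the descriptions are defined sequentially, but must be decoded in parallel. We
show that guessing all values by weighted plurality, and correcting the first error,
succeeds after polylogarithmically many corrections.

Several ingredients are adapted from earlier work. Fractional balanced separators
come from Leighton and Rao~\cite{LR} and, for hypergraphs, from Korchemna et
al.~\cite{Korch}. Lanzinger~\cite{Lanz} bounded their weight by adaptive width with a
minimax argument; the first step of Lemma~\ref{lem:sweep} is a multiplicative-weights
version~\cite{AHK} of that bound. Rounding such a separator at a random threshold,
after grouping vertices by scale, is due to Marx~\cite{Marx}. Our description lengths
are a pointwise form of the entropy argument of Grohe and Marx~\cite{GM}, and resemble
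prediction with specialists~\cite{FSSW}. The use of two shifted dyadic grids is a
standard device in harmonic analysis, and that of expander walks goes back
to~\cite{AKS}.

\subsubsection*{What is left open.}
We do not show membership in LOGCFL, and we do not count solutions. Nor do we settle
the case in which the arity is unbounded and only the \emph{cores} of the queries have
bounded submodular width. That case is fixed-parameter tractable~\cite{CGLP}; we
show that it is in $\mathrm{NP}\cap\mathrm{coNP}$ (Corollary~\ref{cor:conp}).

\section{Preliminaries}

Logarithms are to base two.

\subsection{Hypergraphs}

A \emph{hypergraph} $H=(V,E)$ has non-empty edges $e\subseteq V$, and each vertex lies
in some edge. Vertices in a common edge are \emph{neighbors}. A \emph{path} is a
non-empty sequence of distinct vertices in which consecutive ones are neighbors.
Components are defined by paths. For $s:E\to\mathbb{R}_{\ge0}$, $v\in V$ and
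$U\subseteq V$ we write
\[
|s|=\sum_{e\in E}s(e),\qquad s(v)=\sum_{e\ni v}s(e),\qquad
s[U]=\sum_{e\cap U\neq\emptyset}s(e).
\]
For $\mu:V\to\mathbb{R}_{\ge0}$ we write $\mu(U)=\sum_{v\in U}\mu(v)$. We call $\mu$
a \emph{fractional independent set} if $\mu(e)\le1$ for all $e\in E$.

A \emph{tree decomposition} assigns a set of vertices, called a bag, to each node of a
tree, so that each edge is contained in a bag and the nodes whose bags contain any
given vertex form a subtree. The \emph{adaptive width} $\adw(H)$ is the least real
$w$ such that, for every fractional independent set $\mu$, some tree decomposition has
$\mu(Z)\le w$ for all its bags $Z$. \emph{Submodular width} is defined in the same
way, with $\mu$ ranging over all monotone submodular set functions that vanish on
$\emptyset$ and are at most $1$ on edges. It is therefore at least $\adw(H)$. The
\emph{generalized hypertree width} is the least $k$ such that some tree decomposition
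has each bag contained in a union of $k$ edges.

\begin{lemma}\label{lem:bag}
Let $\nu:E\to\mathbb{R}_{\ge0}$ with $|\nu|=1$. Every tree decomposition of $H$ has a
bag $Z$ such that $\nu[K]\le1/2$ for each component $K$ of $H-Z$.
\end{lemma}

\begin{proof}
Place each edge, with its weight, at a node whose bag contains it. Take a node whose
removal leaves subtrees of weight at most $1/2$, and let $Z$ be its bag. All bags
meeting a component $K$ of $H-Z$ lie in one of these subtrees. So all edges meeting $K$
are placed there.
\end{proof}

\subsection{Structures and instances}

Structures are finite and relational, and relations are given as lists of tuples. The
\emph{hypergraph of} $\rela$ has as edges the sets of entries of the tuples of $\rela$.
Elements that occur in no tuple and relations of arity $0$ are trivial to handle, and
we ignore them; we assume that $\rela$ has at least one tuple. A \emph{core} of $\rela$
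is a minimal (not necessarily induced) substructure to which $\rela$ has a
homomorphism.

Fix an input $(\rela,\relb)$, let $H=(V,E)$ be the hypergraph of $\rela$, and put
$m=|E|$. For $e\in E$, let $R_e$ be the set of maps $e\to B$ that preserve all tuples
of $\rela$ whose set of entries is $e$. The homomorphisms from $\rela$ to $\relb$ are
the maps $x:V\to B$ with $x\res e\in R_e$ for all $e$; we call them \emph{solutions}.
Let $N\ge4$ be an integer, linear in the input length, that bounds $|V|$, $m$, $|B|$ and
every $|R_e|$. Put $L=\log N$. For a partial map $\alpha$ from $V$ to $B$, let
$R_e[\alpha]$ be the set of members of $R_e$ that agree with $\alpha$ on
$e\cap\dom(\alpha)$.

\subsection{Parallel computation}

$\NC^i$ refers to logspace-uniform circuits of bounded fan-in, polynomial size and depth
$O(\log^iN)$. We use that the following are in $\NC^2$: sorting, iterated sums and
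products of rational numbers, connected components, and all-pairs shortest paths
together with the paths themselves~\cite{KR}. The sets $R_e$ are computable in $\NC^2$.
From now on $w\ge1$ is a fixed integer, and constants may depend on it.

\section{Sweeps}\label{sec:sweeps}

We define sweeps and bound the cost of a random threshold
(Section~\ref{sub:basic}), and then compute sweeps that are balanced
(Section~\ref{sub:compute}).

\subsection{Definitions and basic properties}\label{sub:basic}

For $g\in\{0,1\}$, \emph{grid} $g$ consists of the intervals
\[
\big[\,g/3+i2^{-k},\ g/3+(i+1)2^{-k}\,\big),\qquad i\in\mathbb{Z},\ k\ge0 .
\]
We also add the whole line $\mathbb{R}$ to grid $0$. No interval is in both grids, and
two intervals of one grid are nested or disjoint. Let $\|J\|$ be the minimum of $1$ and
the length of $J$. Put
\[
W=108w+1 .
\]

\begin{definition}\label{def:sweep}
A \emph{sweep} of $H$ consists of a function $s:E\to\mathbb{Q}_{>0}$ with $|s|\le W$
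and a grid interval $J(v)$ for each $v\in V$, such that:
\begin{enumerate}\itemsep=0pt
\item[--] (Contact) For each edge $e$, the intervals $J(v)$ with $v\in e$ have a common
point.
\item[--] (Size) For each vertex $v$, we have $1/m\le\|J(v)\|\le6\,s(v)$.
\end{enumerate}
A \emph{threshold} is a number $\tau\in(0,1)$. It partitions $V$ into the \emph{cut}
$X(\tau)=\{v\mid\tau\in J(v)\}$ and the two \emph{sides} $V^-(\tau)$ and $V^+(\tau)$,
which contain the vertices whose intervals lie to the left and to the right of $\tau$,
respectively. The \emph{supports} of the sweep are $V^{\pm}=\bigcup_\tau V^{\pm}(\tau)$.
\end{definition}

By contact, no edge meets both $V^-(\tau)$ and $V^+(\tau)$.

Fix a sweep and a numbering of $V$. Write $u\prec v$ if $J(u)$ and $J(v)$ are in the
same grid and either $J(u)\supsetneq J(v)$, or $J(u)=J(v)$ and $u$ has the smaller
number. By contact, $\prec$ linearly orders the vertices of an edge whose intervals are
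in a given grid. Moreover,
\begin{equation}\label{eq:closed}
u\prec v\text{ and }v\in X(\tau)\quad\Longrightarrow\quad u\in X(\tau).
\end{equation}

We now predict the value of a vertex from those of its $\prec$-smaller neighbors. For
$v\in e$ let $e_{\prec v}=\{u\in e\mid u\prec v\}$ and
$e_{\preceq v}=e_{\prec v}\cup\{v\}$. For a partial map $\alpha$ defined on $v$ and on
its $\prec$-smaller neighbors, put
\[
p_e(v,\alpha)=\frac{|R_e[\alpha\res e_{\preceq v}]|}{|R_e[\alpha\res e_{\prec v}]|},
\qquad
p(v,\alpha)=\sum_{e\ni v}\frac{s(e)}{s(v)}\,p_e(v,\alpha).
\]
Here and below, $0/0$ is read as $0$. If the values on the $\prec$-smaller neighbors are
fixed, then the sum of $p(v,\alpha)$ over all values for $v$ is at most $1$. For a
solution $x$ we have $p(v,x)>0$, and we define the \emph{cost} of $v$ to be
\[
\mu^x(v)=\log\big(1/p(v,x)\big)\ge0 .
\]
This does not depend on a threshold.

For a grid interval $J$, let $E_J$ be the set of edges containing a vertex $v$ with
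$J(v)=J$, and let $s(E_J)$ be their total weight. The \emph{crowding} of a threshold is
\[
\omega(\tau)=\sum_{J\ni\tau}s(E_J)/\|J\| .
\]
Cost will bound the number of assignments that we list, and crowding will bound the
time needed to list them.

\begin{lemma}\label{lem:average}
Let $\tau$ be a random threshold with $\Pr[\tau\in J(v)]\le q\|J(v)\|$ for all $v\in V$.
Then, for every solution $x$ and every $U\subseteq V$:
\begin{enumerate}\itemsep=0pt
\item $\Ex\,\mu^x(X(\tau))\le12qWL$;
\item $\Ex\,\omega(\tau)\le4qWL$;
\item $\Pr[X(\tau)\cap U\neq\emptyset]\le12q\,s[U]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Jensen's inequality, $s(v)\mu^x(v)\le\sum_{e\ni v}s(e)\log(1/p_e(v,x))$. For a
fixed edge $e$ and a fixed grid, the product of the $p_e(v,x)$ telescopes, and is at
least $1/|R_e|$ because $x\res e\in R_e$. Hence $\sum_vs(v)\mu^x(v)\le2WL$. By the size
condition, $\Pr[v\in X(\tau)]\le6q\,s(v)$.

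(2) The expectation is at most $q\sum_Js(E_J)$. By contact and size, an edge lies in
$E_J$ for at most one $J$ of each grid and each length $2^{-k}$ with $0\le k\le L$, and
possibly for $J=\mathbb{R}$. This makes at most $2L+3\le4L$ intervals.

(3) Fix a grid, and consider the maximal intervals of this grid among the $J(v)$ with
$v\in U$. They are pairwise disjoint. Choose for each a vertex $v_J\in U$ with
$J(v_J)=J$. By contact no edge contains two chosen vertices, so
$\sum_J\|J\|\le6\sum_Js(v_J)\le6\,s[U]$. Now add the bounds for the two grids.
\end{proof}

\subsection{Computing balanced sweeps}\label{sub:compute}

Put $c=1/(432w)$. The next lemma is the only place where adaptive width is used.

\begin{lemma}\label{lem:sweep}
There is an $\NC^3$ algorithm that, given $H$ and a non-zero
$\nu:E\to\mathbb{Q}_{\ge0}$, either correctly reports that $\adw(H)>w$, or outputs a
sweep with
\[
\nu[V^-]\le(1-c)|\nu|\quad\text{and}\quad\nu[V^+]\le(1-c)|\nu| .
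\]
The weights $s(e)$ of the sweep are multiples of $1/m$.
\end{lemma}

\begin{proof}
Normalize so that $|\nu|=1$, and put $W_0=9w$. For $y:E\to\mathbb{Q}_{>0}$, the
\emph{$y$-length} of a path is the sum of $y(v)$ over all its vertices, ends included.
A shortest path has at most two vertices in any edge, since otherwise it could be
shortened. Call a pair $(e,f)$ of edges \emph{close} if some path from a vertex of $e$
to a vertex of $f$ has $y$-length less than $1$. Random pairs are drawn from
$\nu\times\nu$.

\medskip\noindent
\emph{Step 1: finding $y$ with $|y|=W_0$ such that a random pair is close with
probability at most $3/4$.}
Start with $z_1(e)=1$ for all $e$, and run at most $n=\lceil4W_0L\rceil$ rounds. In
round $i$, put $y_i=W_0z_i/|z_i|$, and stop if $y_i$ is as required. Otherwise choose a
shortest path for every close pair. Let $\varphi_i(v)$ be the probability that a random
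pair is close and its path contains $v$. Then $\varphi_i(e)\le2$ for each edge $e$, and
\[
\sum_ey_i(e)\varphi_i(e)=\sum_vy_i(v)\varphi_i(v)\le1 .
\]
Set $z_{i+1}(e)=z_i(e)(1+\varphi_i(e)/2)$, so that
$|z_{i+1}|\le(1+1/(2W_0))|z_i|$.

Suppose that no round stops; we show that $\adw(H)>w$. Since $1+u\ge2^u$ on $[0,1]$,
every edge $e$ satisfies
\[
\sum_{i\le n}\varphi_i(e)\le2\log z_{n+1}(e)\le2\log m+\frac{3n}{2W_0}\le\frac{2n}{W_0}.
\]
Thus $\mu=\frac{W_0}{2n}\sum_i\varphi_i$ is a fractional independent set. If
$\adw(H)\le w$, then Lemma~\ref{lem:bag} gives a set $Z$ with $\mu(Z)\le w$ and
$\nu[K]\le1/2$ for all components $K$ of $H-Z$. An edge meets at most one such
component. So the two edges of a random pair meet a common component with probability
$\sum_K\nu[K]^2\le1/2$. In each round, therefore, with probability at least $1/4$ the
pair is close and its path meets $Z$. This gives $\varphi_i(Z)\ge1/4$, and so
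$\mu(Z)\ge W_0/8>w$, a contradiction.

\medskip\noindent
\emph{Step 2: closed intervals.}
Put $r=1/12$. Call $v$ \emph{light} if $y(v)\le r$, and let $H'$ be induced on the light
vertices. We define closed intervals $I(v)$ that satisfy the contact condition and
whose supports, defined as for a sweep, satisfy the required inequalities. If $v$ is
light, $I(v)$ will have length at most $y(v)/r$. If not, we set $I(v)=\mathbb{R}$.

\emph{Case 1:} every component $K$ of $H'$ has $\nu[K]\le1/2$. Divide the components
into two groups, each of $\nu$-weight at most $3/4$. To do so, take as first group a
component of weight at least $1/4$ if there is one; otherwise take components in order
until their weight reaches $1/4$ or none is left. Set $I(v)=\{-1\}$ on the first group
and $I(v)=\{2\}$ on the second.

\emph{Case 2:} some component $K$ of $H'$ has $\nu[K]>1/2$. For $u,v\in K$, let
$\delta(u,v)$ be the least $y$-length of a path from $u$ to $v$ in $H'$, and let
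$\mathrm{B}(u,\lambda)=\{v\in K\mid\delta(u,v)\le\lambda\}$.

Let $Y\subseteq K$ be a maximal set with pairwise distances greater than $4r$. We claim
that $|Y|\le2W_0/r$, and may assume $|Y|\ge2$. For $u\in Y$, take a shortest path in
$H'$ to another member of $Y$, and its longest initial segment of length at most $2r$.
This segment has length greater than $r$, so the edges meeting it have $y$-weight
greater than $r/2$. No edge meets two such segments, as their starting points would
then be within distance $4r$. The claim follows.

The balls $\mathrm{B}(u,4r)$ with $u\in Y$ cover $K$. So there is $u\in K$ with
$\nu[\mathrm{B}(u,4r)]\ge r/(4W_0)=c$; the algorithm finds one by trying all $u$ in
parallel. Set
\[
I(v)=\Big[\frac{\delta(u,v)-y(v)-4r}{r},\ \frac{\delta(u,v)-4r}{r}\Big]
\quad\text{for }v\in K,
\]
and $I(v)=\{2\}$ for the other light vertices. For neighbors $v,v'\in K$ we have
$\delta(u,v)-y(v)\le\delta(u,v')$. This gives contact. It also shows that an edge meeting
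$\mathrm{B}(u,4r)$ misses the right support, which therefore has $\nu$-weight at most
$1-c$. The left support is contained in $\mathrm{B}(u,5r)$. Any two edges meeting this
ball are close, since $10r<1$. Hence its $\nu$-weight is at most $\sqrt{3/4}\le1-c$.

\medskip\noindent
\emph{Step 3: grid intervals.}
Let $s(e)$ be $y(e)/r$ rounded up to a multiple of $1/m$. Then $s(e)\ge1/m$ and
$|s|\le12W_0+1=W$. If $s(v)\ge1/6$, set $J(v)=\mathbb{R}$. Otherwise $v$ is light, and
we choose $k\ge0$ with $2^{-k}/6\le s(v)<2^{-k}/3$. Among the intervals of length
$2^{-k}$, an endpoint in grid $0$ and an endpoint in grid $1$ are at least $2^{-k}/3$
apart. As $I(v)$ is shorter than this, it lies inside an interval of length $2^{-k}$
from one of the grids; let that be $J(v)$. The size condition holds. Enlarging the
intervals preserves contact and can only shrink the supports.

Step~1 has $O(L)$ rounds, each in $\NC^2$, and Steps 2 and 3 are in $\NC^2$. Each round
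lengthens the numbers $z_i(e)$ by an additive amount polynomial in the input length, so
all numbers have polynomial length.
\end{proof}

\section{A tree of sweeps}\label{sec:tree}

We build the tree (Section~\ref{sub:build}), describe the decompositions that it offers
(Section~\ref{sub:regions}), and show that every solution is cheap for one of them
(Section~\ref{sub:choose}).

\subsection{Construction}\label{sub:build}

Put $\kappa=1+c/2$ and $W^*=2W/c$. Fix a positive integer constant $t$ such that, with
$Q=3t$ and $q=2Q^2$,
\begin{equation}\label{eq:t}
72\,t\,q\,W^*\kappa^{-t}\le1/16 .
\end{equation}
Let $D=O(L)$ be the least multiple of $t$ with $\kappa^D>mW^*$. The \emph{nodes} are the
strings over $\{-,+\}$ of length at most $D+t$, ordered by the prefix relation. The
\emph{depth} $|a|$ of a node is its length.

We attach a function $\nu_a:E\to\mathbb{Q}_{>0}$ to each node $a$, and a sweep to each
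node that is not a leaf. At the root, $\nu_a(e)=1/m$. The sweep at $a$ is obtained from
$\nu_a$ by Lemma~\ref{lem:sweep}; we mark everything belonging to it by a subscript
$a$. For $\varepsilon\in\{-,+\}$ we put
\[
\nu_{a\varepsilon}(e)=
\begin{cases}
s_a(e)+\kappa\,\nu_a(e)&\text{if $e$ meets }V_a^\varepsilon,\\
s_a(e)&\text{otherwise.}
\end{cases}
\]
There are polynomially many nodes, and the numbers $\nu_a(e)$ have $O(L)$ bits. Working
level by level, we compute the tree in $\NC^4$, unless some call reports that
$\adw(H)>w$. In the rest of this section and in the next, we assume that the tree has
been computed.

For a proper ancestor $a$ of $b$, let $U(a,b)$ be the intersection of the supports
$V_{a'}^\varepsilon$ over all nodes $a'$ strictly between $a$ and $b$, where
$a'\varepsilon$ is the child of $a'$ on the way to $b$. The empty intersection is $V$.

\begin{lemma}\label{lem:decay}
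The following hold.
\begin{enumerate}\itemsep=0pt
\item $s_a[U(a,b)]\le W^*\kappa^{-(|b|-|a|-1)}$ for every proper ancestor $a$ of $b$.
\item If $|b|=D$, then no vertex lies in all $D$ supports on the way from the root
to $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\nu_{a\varepsilon}|\le W+\kappa(1-c)|\nu_a|\le W+(1-c/2)|\nu_a|$. By
induction, $|\nu_b|\le W^*$ for every node $b$. If $e$ meets $U(a,b)$, then
$\nu_b(e)\ge\kappa^{|b|-|a|-1}s_a(e)$, which gives (1). An edge through a vertex as in
(2) would have $\nu_b(e)\ge\kappa^D/m>W^*$.
\end{proof}

\subsection{Regions and boundaries}\label{sub:regions}

Let $b=\varepsilon_0\cdots\varepsilon_{d-1}$ be a node with $d\le D$, and let
$a_0,\dots,a_{d-1}$ be its proper ancestors in order of depth. A \emph{history} for $b$
is a sequence $\bar\tau=(\tau_0,\dots,\tau_{d-1})$ of thresholds. Write
$X_i=X_{a_i}(\tau_i)$ and $S_i=V_{a_i}^{\varepsilon_i}(\tau_i)$. We define the
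\emph{region}, the \emph{pieces} and the \emph{boundary} of $b$ by
\[
\reg(b)=\bigcap_{i<d}S_i,\qquad
P_i(b)=X_i\cap\bigcap_{i<j<d}S_j,\qquad
\partial(b)=\bigcup_{i<d}P_i(b).
\]
The history is suppressed from the notation. The region and the pieces are pairwise
disjoint. A boundary vertex belongs to the piece of the last cut that contains it.
Each piece $P_i$ can only shrink as we descend, and $P_i(b)\subseteq X_i\cap U(a_i,b)$.
The root has region $V$ and empty boundary. By Lemma~\ref{lem:decay}, regions at depth
$D$ are empty.

\begin{lemma}\label{lem:boundary}
The following hold.
\begin{enumerate}\itemsep=0pt
\item An edge that meets $\reg(b)$ is contained in $\reg(b)\cup\partial(b)$.
\item If $v\in P_i(b)$ and $u\prec_{a_i}v$ is a neighbor of $v$, then $u\in P_j(b)$ for
some $j\ge i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A neighbor of a vertex in $S_j$ lies in $S_j\cup X_j$. So in (1), a vertex of the edge is
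in every $S_j$, or else it is in $P_j(b)$ for the last $j$ such that $X_j$ contains it.
In (2), we have $u\in X_i$ by \eqref{eq:closed}, and the same argument applies to the
indices $j>i$.
\end{proof}

For a solution $x$, put
\[
\cost^x(b)=\sum_{i<d}\mu^x_{a_i}(P_i(b)).
\]

\subsection{Choosing the thresholds}\label{sub:choose}

A \emph{labelling} assigns a threshold $\tau_a$ to each node $a$ of depth less than $D$.
It determines a history for each node of depth at most $D$. Put
\[
\Lambda=256\cdot2^tqW\lceil L\rceil=O(L).
\]

\begin{theorem}\label{thm:choose}
One can compute in $\NC^2$ a set of $N^{O(1)}$ histories, called \emph{admissible},
with the following property. For every solution $x$ there is a labelling such that:
\begin{enumerate}\itemsep=0pt
\item the history of every node of depth at most $D$ is admissible;
\item $\cost^x(b)\le4\Lambda$ for every node $b$ of depth at most $D$;
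\item $\omega_a(\tau_a)\le\Lambda$ for every node $a$ of depth less than $D$.
\end{enumerate}
\end{theorem}

The proof needs some preparation. We use only the thresholds
\[
\tau(\xi,\eta,\rho)=\frac{(Q\xi+\eta)N^2+\rho+1/2}{Q^2N^2},
\qquad 0\le\xi,\eta<Q,\quad 0\le\rho<N^2 ,
\]
with $\xi,\eta,\rho$ integers. We call $\xi$ and $\eta$ the first and second
\emph{digit}, and $\rho$ the \emph{offset}. Fix the digits and let the offset be
uniformly random. An interval of length $\lambda\ge1/m$ contains at most
$\lambda Q^2N^2+1\le2\lambda Q^2N^2$ of our thresholds. So the hypothesis of
Lemma~\ref{lem:average} holds with our constant $q=2Q^2$.

Fix an explicit regular graph of constant degree on the $N^2$ offsets whose non-trivial
normalized eigenvalues have absolute value at most $1/8$. A constant power of the
Margulis--Gabber--Galil graph will do~\cite[Section~8]{HLW}. We recall the hitting
property of walks.

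\begin{lemma}\label{lem:walk}
Let $\rho_1,\rho_2,\dots$ be a random walk from a uniformly random offset, let
$i_1<\dots<i_f$, and let $F_1,\dots,F_f$ be sets of offsets of density at most $1/8$.
Then $\Pr[\rho_{i_j}\in F_j\text{ for all }j]\le4^{-(f-1)}$.
\end{lemma}

\begin{proof}
A positive power $M$ of the transition matrix differs from the averaging operator by
at most $1/8$ in operator norm. So, if $\Pi_j$ is the coordinate projection onto $F_j$,
then $\Pi_jM\Pi_{j+1}$ has norm at most $1/8+1/8$. The probability is at most the
product of $f-1$ such norms.
\end{proof}

Let $\ell=O(D)$ be an integer specified below. Declare a history of length $d\le D$
\emph{admissible} if its offsets are $\rho_{j_0},\dots,\rho_{j_{d-1}}$ for some walk
$\rho_1,\dots,\rho_\ell$ and some indices $j_0\le\dots\le j_{d-1}$. Its digits are
arbitrary. There are $N^22^{O(\ell)}$ walks, at most $2^{\ell+D}$ index sequences of each
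length, and at most $Q^{2D}$ choices of digits. Thus the admissible histories number
$N^{O(1)}$, and can be listed in $\NC^2$.

Call a node whose depth is a multiple of $t$ a \emph{station}. The \emph{block} of a
station $u$ consists of $u$ and its descendants of depth less than $|u|+t$. Its
\emph{horizon} consists of its descendants of depth $|u|+2t$.

Fix a solution $x$. A \emph{task} at a station $u$ with $|u|<D$ consists of two digits
for each node in the block of $u$, and a set $\mathcal{Z}$ of at most six nodes in the
horizon of $u$. An offset $\rho$, used at all nodes of the block, then gives each such
node $a$ a threshold $\tau_a$. We say that $\rho$ \emph{solves} the task if:
\begin{enumerate}\itemsep=0pt
\item[(a)] the sum of $\mu_a^x(X_a(\tau_a))+\omega_a(\tau_a)$ over the block is at most
$\Lambda$;
\item[(b)] $X_a(\tau_a)\cap U(a,z)=\emptyset$ for every $z\in\mathcal{Z}$ and every
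ancestor $a$ of $z$ in the block.
\end{enumerate}
Whether $\rho$ solves a task does not depend on any other thresholds. The number of
tasks at a station is at most a constant $C$.

\begin{lemma}\label{lem:task}
Every task is solved by all but at most a $1/8$ fraction of the offsets.
\end{lemma}

\begin{proof}
A block has fewer than $2^t$ nodes. By Lemma~\ref{lem:average}, the sum in (a) has
expectation at most $2^t\cdot16qWL\le\Lambda/16$. So (a) fails with probability at most
$1/16$. Condition (b) concerns at most $6t$ pairs $(a,z)$, each with $|z|-|a|-1\ge t$. By
Lemmas~\ref{lem:average} and~\ref{lem:decay}, it fails with probability at most
$6t\cdot12qW^*\kappa^{-t}$, which is at most $1/16$ by~\eqref{eq:t}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:choose}.]
Fix a walk $\rho_1,\dots,\rho_\ell$. We describe a procedure that labels the tree block
by block from the root, and afterwards show that it succeeds for some walk. For a
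station $u$, define $\old(u)$ as the part of $\cost^x(u)$ contributed by the pieces
$P_i(u)$ with $i<|u|-t$. We maintain the invariant
\begin{equation}\label{eq:inv}
\old(u)\le2\Lambda .
\end{equation}
The remaining pieces of $u$ come from the preceding block. By (a), the invariant
therefore gives $\cost^x(u)\le3\Lambda$.

\medskip\noindent
\emph{The procedure.}
Suppose that all proper ancestors of the station $u$ have been labelled, where $|u|<D$.
At this point the nodes in the block of $u$ have their first digit fixed; in the block
of the root we take it to be $0$. We now fix the second digit of each node in this
block, and the first digit of each descendant $a$ of $u$ with
$|u|+t\le|a|<|u|+2t$. For each of these nodes, fixing the digit selects one of $Q$
disjoint runs of consecutive thresholds. We call the selected run its \emph{range}.

Say that a vertex $v$ \emph{may reach} a node $z$ of the horizon if, for each of the $2t$
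steps from a node $a$ to a child $a\varepsilon$ on the way from $u$ to $z$, some
threshold $\tau$ in the range of $a$ has $v\in V_a^\varepsilon(\tau)$. At a given node $a$,
at most one of the $Q$ runs has thresholds on both sides of $J_a(v)$. So if the digits
are chosen independently and uniformly, then the expected number of nodes that $v$ may
reach is at most $(1+1/Q)^{2t}\le e^{2/3}\le2$.

Let $\mathsf{load}(z)$ be the part of $\cost^x(u)$ contributed by the vertices of
$\partial(u)$ that may reach $z$. By averaging, we can fix the digits so that
\[
\sum_z\mathsf{load}(z)\le2\,\cost^x(u)\le6\Lambda .
\]
Let $\mathcal{Z}$ be the set of nodes with $\mathsf{load}(z)>\Lambda$. It has at most six
members, so we have defined a task at $u$.

Scan the walk, starting just after the position used by the preceding station on the
path to $u$, or at position $1$ if $u$ is the root. Use the first offset that solves the
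task to label the block of $u$. If the walk runs out, the procedure \emph{fails}.

\medskip\noindent
\emph{The invariant.}
It is trivial for stations of depth $0$ and $t$. Let $z$ be a deeper station whose proper
ancestors have been labelled. Let $u$ and $u'$ be its ancestors of depth $|z|-2t$ and
$|z|-t$. Write $\old(z)=c_1+c_2$, where $c_1$ comes from the pieces with $i<|u|$, and
$c_2$ comes from the block of $u$.

The thresholds on the way from $u$ to $z$ lie in the ranges that were fixed at $u$. So
every vertex of a piece $P_i(z)$ with $i<|u|$ may reach $z$, and
$c_1\le\mathsf{load}(z)$. Since pieces shrink, we also have $c_1\le\old(u')\le2\Lambda$.
By (a), $c_2\le\Lambda$.

If $z\notin\mathcal{Z}$, then $c_1+c_2\le\Lambda+\Lambda$. If $z\in\mathcal{Z}$, then by
(b) the pieces of $z$ from the block of $u$ are empty, so $c_2=0$. In both cases
\eqref{eq:inv} holds for $z$.

Suppose that the procedure does not fail. A node inside a block has cost at most that of
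its station plus $\Lambda$, which gives (2). Condition (a) gives (3). The positions used
along a branch do not decrease, which gives (1).

\medskip\noindent
\emph{A successful walk exists.}
Suppose that the procedure fails at the station $u$. Record the node $u$, the tasks at
all stations on the path to $u$ including $u$, and the set of positions used by the
stations before $u$. There are at most $2^DC^D2^\ell$ possible records. A record
determines, for each of at least $\ell-D$ unused positions $i$, a task that $\rho_i$ does
not solve. By Lemmas~\ref{lem:task} and~\ref{lem:walk}, a random walk is consistent with
a fixed record with probability at most $4^{-(\ell-D-1)}$. So the procedure fails with
probability at most
\[
2^DC^D2^\ell\,4^{-(\ell-D-1)}=4\,(8C)^D\,2^{-\ell}.
\]
This is less than $1$ for $\ell=3+D\lceil\log(8C)\rceil$.
\end{proof}

\section{Parallel evaluation}\label{sec:eval}

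The procedure just given depends on $x$, and the algorithm never runs it. The algorithm
tries all admissible histories, and for each lists the cheap assignments to the
boundary.

\subsection{Listing boundary assignments}

\begin{lemma}\label{lem:list}
Given the tree, a node $b$ of depth $d\le D$ and an admissible history $\bar\tau$ for
$b$, one can compute in $\NC^5$ a list of $N^{O(1)}$ maps $\partial(b)\to B$ with the
following property. If $\omega_{a_i}(\tau_i)\le\Lambda$ for all $i<d$, then the list
contains $x\res\partial(b)$ for every solution $x$ with $\cost^x(b)\le4\Lambda$.
\end{lemma}

\begin{proof}
Order $\partial(b)$ by taking the pieces in the order $P_{d-1}(b),\dots,P_0(b)$, and
ordering $P_i(b)$ by a linear extension of $\prec_{a_i}$. A \emph{prefix} is a map from
an initial segment of this order to $B$. The \emph{probability} of a prefix $\alpha$ is
the product, over $v\in\dom(\alpha)$, of $p_{a_i}(v,\alpha)$, where $v\in P_i(b)$. By
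Lemma~\ref{lem:boundary}(2), the factor for $v$ depends only on the values of $v$ and of
earlier vertices. Hence the probabilities of the prefixes of a given length sum to at
most $1$.

Call a prefix \emph{likely} if its probability is at least $2^{-4\Lambda}$. There are at
most $(N+1)2^{4\Lambda}=N^{O(1)}$ likely prefixes. If $x$ is a solution with
$\cost^x(b)\le4\Lambda$, then all prefixes of $x\res\partial(b)$ are likely.

For a prefix $\alpha$ and a vertex $v\in P_i(b)\setminus\dom(\alpha)$, the \emph{default
value} of $v$ is the first $\beta\in B$ that maximizes
\[
f_{v,\alpha}(\beta)=\sum_{e\ni v}\frac{s_{a_i}(e)}{s_{a_i}(v)}\cdot
\frac{|R_e[\alpha\cup\{v\mapsto\beta\}]|}{|R_e[\alpha]|}.
\]
All default values for $\alpha$ can be computed at once. Since
$\sum_\beta f_{v,\alpha}(\beta)\le1$, every other value $\beta$ has
$f_{v,\alpha}(\beta)\le1/2$.

The algorithm keeps a set of likely prefixes, initially containing the empty one. In a
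round, it extends each prefix $\alpha$ in the set in all of the following ways: by the
default values for $\alpha$ on any number of the next vertices, followed optionally by an
arbitrary value on one further vertex. It adds the likely extensions to the set, and
removes duplicates by sorting. A round is in $\NC^2$. After
$1+\lceil6LD\Lambda\rceil=O(L^3)$ rounds, it outputs the prefixes defined on all of
$\partial(b)$.

Let $x$ be as in the statement, and let $\alpha_0$ be empty. If $x$ takes the default
values for $\alpha_k$ on all remaining vertices, let $\alpha_{k+1}=x\res\partial(b)$ and
stop. Otherwise let $v$ be the first vertex at which it does not, and let $\alpha_{k+1}$
be the prefix of $x$ ending with $v$. We call this a \emph{correction at} $v$. The prefix
$\alpha_k$ is in the set after $k$ rounds, so it remains to count corrections.

Fix $i<d$ and a grid interval $J\ni\tau_i$, and write $s=s_{a_i}$. The quantity
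\[
\Phi_k=\sum_{e\in E_J}s(e)\log|R_e[\alpha_k]|
\]
does not increase with $k$. It lies between $0$ and $L\,s(E_J)$, because
$x\res e\in R_e[\alpha_k]$. Consider a correction at a vertex $v\in P_i(b)$ with
$J_{a_i}(v)=J$. All edges containing $v$ are in $E_J$, and $\alpha_{k+1}$ extends
$\alpha_k\cup\{v\mapsto x(v)\}$. By Jensen's inequality,
\[
\Phi_k-\Phi_{k+1}
\ \ge\ \sum_{e\ni v}s(e)\log\frac{|R_e[\alpha_k]|}{|R_e[\alpha_k\cup\{v\mapsto x(v)\}]|}
\ \ge\ s(v)\log\frac1{f_{v,\alpha_k}(x(v))}
\ \ge\ s(v)\ \ge\ \frac{\|J\|}{6}.
\]
So there are at most $6L\,s(E_J)/\|J\|$ such corrections. Summing over $J\ni\tau_i$ gives
at most $6L\,\omega_{a_i}(\tau_i)\le6L\Lambda$ corrections in $P_i(b)$. Summing over $i$
gives at most $6LD\Lambda$ in total.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Compute the tree of Section~\ref{sub:build}. If a call to Lemma~\ref{lem:sweep} reports
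that $\adw(H)>w$, pass on this report. Otherwise, compute the lists of
Lemma~\ref{lem:list} for all nodes of depth at most $D$ and all their admissible
histories in parallel. A \emph{state} is a triple $(b,\bar\tau,\alpha)$ with $\alpha$ in
the list for $b$ and $\bar\tau$. There are polynomially many states.

We \emph{accept} all states of depth $D$. We accept a state $(b,\bar\tau,\alpha)$ of
smaller depth if there are a threshold $\tau$ and accepted states
$(b{-},\bar\tau\tau,\alpha^-)$ and $(b{+},\bar\tau\tau,\alpha^+)$ such that
\begin{enumerate}\itemsep=0pt
\item[--] $\gamma=\alpha\cup\alpha^-\cup\alpha^+$ is a function, and
\item[--] $\gamma\res e\in R_e$ for each edge $e\subseteq\dom(\gamma)$.
\end{enumerate}
Note that $\dom(\gamma)=\partial(b)\cup X_b(\tau)$. Acceptance is computed in $D$ stages,
each in $\NC^2$. The root has a single state, with empty history and empty map. We claim
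that it is accepted if and only if a solution exists.

Let $x$ be a solution, and take the labelling given by Theorem~\ref{thm:choose}. By
Lemma~\ref{lem:list}, each node $b$ of depth at most $D$ has the state formed by its
history and $x\res\partial(b)$. By induction from depth $D$ upwards, all these states are
accepted.

For the converse, we show that if $(b,\bar\tau,\alpha)$ is accepted, then $\alpha$
extends to a map $h$ on $\reg(b)\cup\partial(b)$ with $h\res e\in R_e$ for every edge $e$
meeting $\reg(b)$. At depth $D$ the region is empty. At smaller depth, take the accepted
states at the children and their extensions $h^-,h^+$. The three sets $\reg(b{-})$,
$\reg(b{+})$ and $\partial(b)\cup X_b(\tau)$ are pairwise disjoint, and together they
cover $\reg(b)\cup\partial(b)$. Define $h$ on them by $h^-$, $h^+$ and $\gamma$
respectively. By Lemma~\ref{lem:boundary}(1), an edge meeting $\reg(b{\pm})$ lies in the
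domain of $h^\pm$, on which the combined map agrees with $h^\pm$. Any other edge meeting
$\reg(b)$ lies in $\partial(b)\cup X_b(\tau)$, and was checked directly. At the root, $h$
is a solution.

To output a solution, record one witness for each accepted state, and follow the
witnesses down from the root in $D$ parallel stages. The total depth is $O(\log^5N)$.
\hfill$\Box$

\begin{remark}
Suppose that the tuples of $\relb$ carry integer weights written in binary, and that a
homomorphism is weighted by summing over the images of the tuples of $\rela$. Each edge
has exactly one node whose region it meets while missing the regions of both children.
Charging the edge at that node, and minimizing over witnesses, yields a homomorphism of
minimum weight in $\NC^5$. This is correct because the proof above captures every
solution.
\end{remark}

\section{Complexity classification}\label{sec:class}

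\subsection{Classes of hypergraphs}

We use the following hardness result~\cite{Lanz}: if a computably enumerable class $\fH$
of hypergraphs has unbounded submodular width, then $\HOMP{\fH}$ is W[1]-hard.

\begin{corollary}\label{cor:hyper}
Assume $\mathrm{FPT}\neq\mathrm{W}[1]$, and let $\fH$ be a computably enumerable class of
hypergraphs. The following are equivalent.
\begin{enumerate}\itemsep=0pt
\item $\fH$ has bounded submodular width.
\item $\HOM{\fH}$ is in $\NC$.
\item $\HOM{\fH}$ is solvable in polynomial time.
\item $\HOMP{\fH}$ is fixed-parameter tractable.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} gives $(1\Rightarrow2)$, with no assumption. The implications
$(2\Rightarrow3)$ and $(3\Rightarrow4)$ are trivial, and $(4\Rightarrow1)$ is the quoted
result.
\end{proof}

\subsection{Classes of structures}

For a class of structures, what matters is the width of the cores, and the core is not
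given with the input. Theorem~\ref{thm:main} still yields short certificates.

\begin{corollary}\label{cor:conp}
If the cores of the structures in $\fA$ have bounded submodular width, then the promise
problem $\HOM{\fA}$ is in $\mathrm{NP}\cap\mathrm{coNP}$.
\end{corollary}

\begin{proof}
Let $w$ bound the width. A \emph{no} instance is certified by a substructure of $\rela$
on which the algorithm of Theorem~\ref{thm:main} reports that there is no homomorphism to
$\relb$. Such a report is always correct, and on a \emph{no} instance the core is such a
substructure.
\end{proof}

When the bags can be covered by boundedly many tuples, the core need not be found. The
next proof plays the cover game of Chen and Dalmau~\cite{CD} for logarithmically many
rounds, an idea used by Grohe and Verbitsky~\cite{GV} for graph isomorphism.

\begin{theorem}\label{thm:cores}
If the cores of the structures in $\fA$ have bounded generalized hypertree width, then
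$\HOM{\fA}$ is in $\NC^2$.
\end{theorem}

\begin{proof}
Let $k$ bound the width. Let $\mathcal{S}$ be the family of unions of at most $4k$ edges
of the hypergraph of $\rela$, including $\emptyset$. For $S\in\mathcal{S}$, let $G_0(S)$
be the set of maps $S\to B$ that preserve all tuples of $\rela$ with entries in $S$. It
has at most $N^{4k}$ members. Let $G_{i+1}(S)$ consist of those $g\in G_i(S)$ such that,
for every $S'\in\mathcal{S}$, some $g'\in G_i(S')$ agrees with $g$ on $S\cap S'$. Accept
if $G_n(\emptyset)$ is non-empty, where $n=2\lfloor L\rfloor+1$. The sets $G_0(S)$ and
the agreement relation are computable in $\NC^2$, and each further stage is in $\NC^1$.
If there is a homomorphism, its restrictions survive all stages, so we accept.

Conversely, take a decomposition of the core that witnesses width at most $k$, on a tree
$T$ with at most $N$ nodes. Consider a subtree $T'$ adjacent to at most three nodes
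outside it, and let $Z$ be the union of the bags of those nodes. Put
$\psi(T')=2\lfloor\log|T'|\rfloor+1$, plus one more if there are three such nodes. We
claim that if $Z\subseteq S$, $g\in G_i(S)$ and $i\ge\psi(T')$, then $g\res Z$ extends to
the bags of $T'$ so as to preserve all tuples of the core that lie in one of these bags.

If $T'$ has at most two outside neighbors, let $a$ be a centroid of $T'$. If it has three,
let $a\in T'$ be their median. In either case, every component $T''$ of $T'-a$ has at most
three outside neighbors and $\psi(T'')<\psi(T')$. Choose $S'\in\mathcal{S}$ containing $Z$
and the bag of $a$, and choose $g'\in G_{i-1}(S')$ agreeing with $g$ on $Z$. By induction,
apply the claim to $g'$ and each component. The resulting extensions agree with each other
and with $g'$ on $Z$ and the bag of $a$, by the connectivity condition of the
decomposition. This proves the claim.

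Taking $T'=T$ and $S=\emptyset$ shows that, if we accept, then the core has a homomorphism
to $\relb$, and hence so does $\rela$.
\end{proof}

\begin{corollary}\label{cor:arity}
Assume $\mathrm{FPT}\neq\mathrm{W}[1]$, and let $\fA$ be a computably enumerable class of
structures of bounded arity. Then $\HOMP{\fA}$ is fixed-parameter tractable if and only if
$\HOM{\fA}$ is in $\NC^2$.
\end{corollary}

\begin{proof}
If $\HOMP{\fA}$ is fixed-parameter tractable, then the cores have bounded treewidth by
Grohe's theorem~\cite{Grohe}. They then have bounded generalized hypertree width, and
Theorem~\ref{thm:cores} applies. The converse is trivial.
\end{proof}

\end{document}
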